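\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Bohr}{Bohr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[Double recurrence along the shifted primes]{Quasi-polynomial bounds for double recurrence along the shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $N$, a subset of $\{1,\dots,N\}$ containing no three-term arithmetic progression with common difference $p-1$, $p$ prime, has at most $N\exp(-(\log N)^c)$ elements. The same holds for $p+1$ and for every three point linear pattern. The best previous bound was $N\exp(-(\log\log N)^c)$, and by Behrend's example the new bound has the optimal shape. We also count such progressions, and deduce a quasi-polynomial lower bound in the double recurrence theorem of Frantzikinakis, Host, and Kra. The proof replaces the $W$-trick by Brun's sieve, run inside a Bohr set provided by the method of Kelley and Meka.
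\end{abstract}

\maketitle

\section{Introduction}
\subsection{Results about the primes}
Sieving out the primes below a threshold $z$ produces the \emph{Cram\'er model}
$$
\Lambda_z(n)=\prod_{p<z}\frac{p}{p-1}\one_{p\nmid n}
$$
for the von Mangoldt function $\Lambda$. On $[N]=\{1,\dots,N\}$, with $N$ large, we use the threshold
$$
Q=\exp\bigl((\log N)^{1/10}\bigr).
$$
The model has to be corrected when there is an exceptional zero. If $c_0>0$ is a small absolute constant, then at most one primitive real character $\chi$, of conductor $q_0<Q$, has a zero $\beta$ of its $L$-function in $(1-c_0/\log Q,1)$, and this zero is unique. Following Tao and Ter\"av\"ainen~\cite{TT}, put
$$
\tilde\Lambda(n)=\Lambda_Q(n)\bigl(1-\chi(n)n^{\beta-1}\bigr)
$$
if $\beta$ exists, and $\tilde\Lambda=\Lambda_Q$ otherwise. We need the following estimates for the third Gowers norm (defined in Section~\ref{sec:nt}).

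\begin{theorem}[\bf Leng; Tao and Ter\"av\"ainen]\label{T:primes}
There is an absolute constant $c_1>0$ such that
$$
\Vert\Lambda-\tilde\Lambda\Vert_{U^3[N]}\ll\exp\bigl(-(\log N)^{c_1}\bigr)
$$
and, if the exceptional zero exists, $\Vert\tilde\Lambda-\Lambda_Q\Vert_{U^3[N]}\ll q_0^{-c_1}$.
\end{theorem}

The first estimate is \cite[Theorem~6]{L2} (see also \cite{L1} and \cite[Proposition~4.6]{MTW}), and the second is \cite[Theorem~2.5]{TT}.

\subsection{Double recurrence along primes}
S\'ark\"ozy~\cite{Sa} proved that a set of integers of positive upper density has two elements differing by $p-1$ for some prime $p$. Frantzikinakis, Host, and Kra~\cite{FHK} extended this to three-term progressions, with $p-1$ or $p+1$ as the difference, by proving that
\begin{equation}\label{E:FHK}
\liminf_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}\mu\bigl(A\cap T^{-(p\mp1)}A\cap T^{-2(p\mp1)}A\bigr)>0
\end{equation}
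for every measure preserving system $(X,\mathcal X,\mu,T)$ and every $A\in\mathcal X$ of positive measure. Longer, polynomial, and multidimensional patterns were treated in \cite{WZ,BLZ,FHK2}. None of these multiple recurrence results comes with a bound.

How dense can a subset of $[N]$ avoiding such a pattern be? For two points, Ruzsa and Sanders~\cite{RS} obtained the bound $\exp(-c(\log N)^{1/4})$, and Green~\cite{G} obtained $N^{-c}$. For three-term progressions with arbitrary difference, Kelley and Meka~\cite{KM} obtained $\exp(-(\log N)^c)$; the best exponent to date is due to Raghavan~\cite{R}. For three-term progressions with difference $p-1$, much less was known. Tao and Ter\"av\"ainen~\cite{TT} proved the bound $\exp(-(\log\log\log N)^c)$. Leng~\cite{L1} improved it to
\begin{equation}\label{E:old}
\exp\bigl(-(\log\log N)^c\bigr)
\end{equation}
in the absence of exceptional zeros, and suggested that a quasi-polynomial bound should hold. Recently Krause, Mousavi, Tao, and Ter\"av\"ainen~\cite{KMTT} proved \eqref{E:old} unconditionally.

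We obtain the quasi-polynomial bound, together with a count. Throughout, we fix integers $0=a_0<a_1<a_2$ and a sign $s\in\{1,-1\}$. Every pattern $x,x+bn,x+b'n$ with distinct nonzero integers $b,b'$ takes the form $x,x+a_1n,x+a_2n$ after a change of base point.

\begin{theorem}\label{T:main}
There are an absolute constant $c>0$ and a constant $C=C(a_1,a_2)$ with the following property. Let $N\ge C$, let $\exp(-(\log N)^c)\le\alpha\le1$, and let $A\subset[N]$ have at least $\alpha N$ elements. Then the number of pairs $(x,p)$, with $p$ prime, such that
$$
x,\quad x+a_1(p-s),\quad x+a_2(p-s)\ \in A
$$
is at least
$$
\exp\bigl(-C\log^{43}(2/\alpha)\bigr)\frac{N^2}{\log N}.
$$
In particular, if $N\ge C$ and $A\subset[N]$ contains no such pattern, then
$$
|A|<N\exp\bigl(-(\log N)^c\bigr).
$$
\end{theorem}

Behrend~\cite{Be} constructed sets of density $\exp(-O(\sqrt{\log N}))$ with no three-term progression at all, so $c$ cannot exceed $1/2$. Summing over dyadic intervals, we see that every set of positive integers with divergent sum of reciprocals contains a three-term progression with difference $p-1$, and one with difference $p+1$. The bound \eqref{E:old} is too weak to give this.

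The ergodic form of the result is a quantitative version of \eqref{E:FHK}.

\begin{theorem}\label{T:recurrence}
There is a constant $C=C(a_1,a_2)$ such that, for every measure preserving system $(X,\mathcal X,\mu,T)$, every $A\in\mathcal X$ with $\mu(A)=\alpha>0$, and every $N$ with $\log N\ge C(1+\log(1/\alpha))^C$,
$$
\frac1{\pi(N)}\sum_{p\le N}\mu\bigl(A\cap T^{-a_1(p-s)}A\cap T^{-a_2(p-s)}A\bigr)\ge\exp\bigl(-C\log^{43}(2/\alpha)\bigr).
$$
\end{theorem}

We have not tried to optimize the exponent $43$. An example in Section~\ref{sec:recur} shows that it cannot be taken below $2$.

\subsection{Avoiding the $W$-trick}
The earlier three-term bounds all rely on the $W$-trick. One restricts the difference to multiples of $W=\prod_{p<w}p$, along which the shifted primes are uniform up to an error $w^{-c}$. This error must be smaller than the density of progressions in $A$, so $w$ is at least a power of $1/\alpha$. On the other hand, $W\le N$ forces $w\ll\log N$. This is where a logarithm is lost.

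The loss has nothing to do with the distribution of the primes, since it already occurs for the Cram\'er model. Most of our work goes into the following statement, in which ``large'' depends only on $a_1,a_2$.

\begin{theorem}\label{T:model}
Let $\ell$ be a large even integer, let $\log N\ge\ell^{430}$, and let $A\subset[N]$ satisfy $|A|\ge4e^{-\ell}N$. Then
$$
\sum_{x\in\Z}\sum_{n\ge1}\Lambda_Q(n+s)\prod_{j=0}^2\one_A(x+a_jn)\ge e^{-\ell^{42}}N^2.
$$
\end{theorem}

We still single out the primes below a power $w$ of $1/\alpha$, but we never pass to multiples of their product. Instead, in Section~\ref{sec:bohr} we find a Bohr set on which the progressions of $A$ have the expected distribution modulo \emph{every} $q$ up to a quasi-polynomial bound. The relative error is only a negative power of $\log(1/\alpha)$. This is enough, because Brun's sieve expands $\Lambda_w$ into congruence conditions of total mass $O(\log^2w)$. The primes above $w$ are then handled by a Gowers norm estimate along a long progression which almost preserves the Bohr set, so that the error is small relative to that set. These steps are carried out in Section~\ref{sec:model}, and Theorems~\ref{T:main} and~\ref{T:recurrence} are deduced in Section~\ref{sec:recur}.

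Several ingredients are borrowed. Lemmas~\ref{L:sift} and~\ref{L:count} are the sifting and unbalancing arguments of Kelley and Meka~\cite{KM}, arranged on Bohr sets as by Bloom and Sisask~\cite{BS}, with the graph form of decoupling used by Kelley, Lovett, and Meka~\cite{KLM}. We prove them in full because we need a two-sided count for three different sets, with polynomial dependence on the accuracy. Lemma~\ref{L:compare} is a localized version of the stability of the Cram\'er model \cite[Proposition~1.2]{TT}. For two points, the idea of treating small moduli by density increments goes back to \cite{Sa,RS}.

\section{Notation, Gowers norms, and Bohr sets}\label{sec:nt}

Implied constants, and the meaning of ``large'', may depend on $a_1,a_2$ and on nothing else. The letter $p$ always denotes a prime. For a random variable $Y$ we write $\norm{Y}_k=(\E|Y|^k)^{1/k}$. We use without comment Mertens' estimates $0\le\Lambda_z\ll\log z$ and $\sum_{p<z}1/p=\log\log z+O(1)$.

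For a real function $\theta$ on $\Z/M\Z$,
$$
\norm{\theta}_{U^3(\Z/M\Z)}^8=\E_{x,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}\theta(x+\omega_1h_1+\omega_2h_2+\omega_3h_3).
$$
For $\theta$ on $[N]$, the norm $\norm{\theta}_{U^3[N]}$ is $\Vert\theta\one_{[N]}\Vert_{U^3(\Z/M\Z)}/\Vert\one_{[N]}\Vert_{U^3(\Z/M\Z)}$ for any $M>8N$.

Let $G=\Z/M\Z$ with $M$ prime. For a set $\Gamma$ of characters of $G$, the \emph{Bohr set} of rank $|\Gamma|$ and radius $\rho$ is
$$
B=\Bohr(\Gamma,\rho)=\{x\in G:|\gamma(x)-1|\le\rho\text{ for all }\gamma\in\Gamma\}.
$$
It is symmetric and contains $0$. We write $B_\delta=\Bohr(\Gamma,\delta\rho)$. A Bohr set of rank $d$ is \emph{regular} if $\bigl||B_{1+\delta}|/|B|-1\bigr|\le12d|\delta|$ whenever $|\delta|\le1/12d$. The following facts are standard; see \cite[Section~4]{SS} for the first three.
\begin{enumerate}
\item[(B1)] If $B$ has rank $d$ and radius $\rho\le2$, then $|B|\ge(\rho/2\pi)^dM$.
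\item[(B2)] For every $B$, some $B_\delta$ with $1/2\le\delta\le1$ is regular.
\item[(B3)] If $B$ is regular of rank $d$ and $\delta\le1/12d$, then $|B+B_\delta|\le2|B|$, and $|B\triangle(B+y)|\le24d\delta|B|$ for all $y\in B_\delta$.
\item[(B4)] If $\lambda\ne0$ in $G$, then $\{\lambda x:x\in B\}$ is a Bohr set with the same rank and radius as $B$, and is regular if $B$ is. (Replace each $\gamma$ by $x\mapsto\gamma(\lambda^{-1}x)$.)
\end{enumerate}

We also need an almost-periodicity theorem. It is \cite[Theorem~5.4]{SS}, applied to the convolution $\one_{-Y}*\one_X*\one_{-S}$ and with the whole of $B$ as the set of admissible shifts.

\begin{theorem}[\bf Schoen and Sisask]\label{T:SS}
Let $0<\eps<1$ and let $B\subset G$ be a regular Bohr set of rank $d$ and radius $\rho$. Let $X,Y,S\subset G$ be nonempty, with $\eta=|X|/|S|\le1$ and $|Y+B|\le K|Y|$. Put
$$
d'=\eps^{-2}\log^2(2/\eps\eta)\log(2/\eta)\log(2K).
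$$
Then there is a regular Bohr set $B'$, of rank at most $d+O(d')$ and of radius $\rho'$ with $\rho\eps\eta^{1/2}/(d^2d')\ll\rho'\le\rho$, such that
$$
\bigl|\Pr(b-b'+y\in S)-\Pr(b-b'\in S)\bigr|\le\eps\qquad\text{for all }y\in B',
$$
where $b,b'$ are independent and uniform on $X,Y$ respectively.
\end{theorem}

\section{Some lemmas}\label{sec:lemmas}

For integers $g\ge0$ and $J\ge1$, the Bonferroni inequality reads
\begin{equation}\label{E:bonf}
\Bigl|\one_{g=0}-\sum_{0\le j<J}(-1)^j\binom gj\Bigr|\le\binom gJ.
\end{equation}
It gives the following form of Brun's pure sieve.

\begin{lemma}\label{L:brun}
Let $z$ be large, let $1\le D\le6$, and let $L\ge z^{3\log z}$ be an integer. For each $p<z$, let $\Omega_p\subset(\Z/p\Z)^D$ have density $\delta_p\le8/p$. Then the proportion of $t\in[L]^D$ such that $t\bmod p\notin\Omega_p$ for all $p<z$ is
$$
\prod_{p<z}(1-\delta_p)+O(z^{-2}).
$$
\end{lemma}
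\begin{proof}
Let $J=\lceil\log z\rceil$. Consider the squarefree $q$ with at most $J$ prime factors, all less than $z$. They satisfy $q\le z^J$, and the proportion of $t$ with $t\bmod p\in\Omega_p$ for all $p\mid q$ is $\prod_{p\mid q}\delta_p+O(q/L)$. Apply \eqref{E:bonf} to the number of $p<z$ with $t\bmod p\in\Omega_p$, and also to the number of successes among independent trials of probabilities $\delta_p$. Comparing expectations, the error in the lemma is
$$
\ll\frac{z^{2J}}L+\frac1{J!}\Bigl(\sum_{p<z}\frac8p\Bigr)^J
\le z^{2-\log z}+\Bigl(\frac{9e\log\log z}{\log z}\Bigr)^J\ll z^{-2}.\qedhere
$$
\end{proof}

We repeatedly use the substitution
\begin{equation}\label{E:subst}
(x,n)\longmapsto(x-a_1u_1-a_2u_2,\ n+u_0+u_1+u_2).
\end{equation}
It moves $x+a_jn$ by $\sum_i(a_j-a_i)u_i$, which does not involve $u_j$. This allows us to apply the next, standard, inequality.

\begin{lemma}\label{L:cs}
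Let $u_0,u_1,u_2$ be independent, each uniform on a finite subset of an abelian group, and let $\theta$ be a real function on the group. For $j=0,1,2$, let $b_j$ be a function of $(u_0,u_1,u_2)$ with values in $[-1,1]$ that does not depend on $u_j$. Then
$$
\bigl|\E\,\theta(u_0+u_1+u_2)b_0b_1b_2\bigr|^8\le\E\prod_{\omega\in\{0,1\}^3}\theta\bigl(u_0^{(\omega_0)}+u_1^{(\omega_1)}+u_2^{(\omega_2)}\bigr),
$$
where $u_j^{(0)},u_j^{(1)}$ are independent copies of $u_j$.
\end{lemma}
\begin{proof}
For $j=0,1,2$ in turn, apply the Cauchy--Schwarz inequality in all variables other than $u_j$. This duplicates $u_j$ and removes all copies of $b_j$.
\end{proof}

The next lemma compares two Cram\'er models under any distribution that is almost invariant along a long progression. The bound does not depend on how sparse the distribution is.

\begin{lemma}\label{L:compare}
Let $w$ be large, $z\ge w$, $L=\lceil z^{3\log z}\rceil$, and let $h\ge1$ be an integer. Let $(x,n)$ be a random element of $G\times\Z$ whose law changes by at most $\tau$ in $\ell^1$ norm on adding $(hj,hj')$, for any integers $|j|,|j'|\le3a_2L$. Then, for every $A\subset G$,
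\begin{multline*}
\Bigl|\E\,(\Lambda_z-\Lambda_w)(n+s)\prod_{j=0}^2\one_A(x+a_jn)\Bigr|\\
\ll w^{-1/8}\log w+(\log z)\Bigl(\tau+\sum_{p\mid h,\ p\ge w}\Bigl(\frac1p+\Pr(p\mid n+s)\Bigr)\Bigr).
\end{multline*}
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the set of primes in $[w,z)$ dividing $h$, and let $\Lambda^*$ be $\Lambda_z$ with the factors for $p\in\mathcal R$ omitted. We can assume that $\sum_{p\in\mathcal R}1/p\le1$, as otherwise the bound is trivial. Then
$$
|\Lambda_z(y)-\Lambda^*(y)|\ll(\log z)\sum_{p\in\mathcal R}\Bigl(\frac1p+\one_{p\mid y}\Bigr),
$$
so we can replace $\Lambda_z-\Lambda_w$ by $\theta=\Lambda^*-\Lambda_w$.

Let $u_0,u_1,u_2$ be independent and uniform on $[L]$, and make the substitution \eqref{E:subst} with $hu_i$ in place of $u_i$. This costs $O(\tau\log z)$. By Lemma~\ref{L:cs}, it now suffices to show that for every $y\in\Z$,
\begin{equation}\label{E:box}
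\E\prod_{\omega\in\{0,1\}^3}\theta(y+h\psi_\omega)\ll\frac{(\log w)^8}w,
\qquad \psi_\omega=u_0^{(\omega_0)}+u_1^{(\omega_1)}+u_2^{(\omega_2)}.
\end{equation}
The left side equals $\sum_{I\subset\{0,1\}^3}(-1)^{|I|}E_I$, where
$$
E_I=\E\prod_{\omega\in I}\Lambda^*(y+h\psi_\omega)\prod_{\omega\notin I}\Lambda_w(y+h\psi_\omega).
$$
The primes $p<w$ dividing $h$ contribute a factor that depends only on $y$. Every other prime that occurs excludes at most eight affine hyperplanes of $(\Z/p\Z)^6$. Hence Lemma~\ref{L:brun} gives
$$
E_I=V_0\prod_{w\le p<z,\ p\nmid h}V_{p,I}+O(z^{-2}\log^8z).
$$
Here $V_0$ is the contribution of the primes below $w$; it is independent of $I$ and is $O((\log w)^8)$. No two of the forms $\psi_\omega$ are proportional modulo $p$, so
$$
V_{p,I}=\Bigl(1-\frac1p\Bigr)^{-|I|}\Bigl(1-\frac{|I|}p+O(p^{-2})\Bigr)=1+O(p^{-2}).
$$
Thus $E_I=V_0+O((\log w)^8/w)$. The main terms cancel in the alternating sum, and \eqref{E:box} follows.
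\end{proof}

\section{Counting on Bohr sets}\label{sec:bohr}

In this section and the next, $\ell$, $N$, and $A$ are as in Theorem~\ref{T:model}. Choose a prime $M\in(2N,4N]$ and regard $A$ as a subset of $G=\Z/M\Z$, where it has density at least $e^{-\ell}$. Put
$$
\eps=\ell^{-3},\qquad k=\ell^4,\qquad H=\lceil e^{\ell^3}\rceil,\qquad\kappa=e^{-\ell^4}.
$$

\subsection{Choice of the Bohr sets}
For $r\ge0$, let $\mathcal B_r$ be the family of regular Bohr sets of rank at most $1+r\ell^{27}$ and radius in $[e^{-r\ell^6},1]$. Let $\sigma_r$ be the largest density of $A$ on a translate of a member of $\mathcal B_r$. The trivial character shows that $G\in\mathcal B_0$, so
$$
e^{-\ell}\le\sigma_0\le\sigma_1\le\dots\le1.
$$
Since $(1+\eps)^{2\ell^4}>e^\ell$, there is an $r\le2\ell^4$ with $\sigma_{r+1}\le(1+\eps)\sigma_r$. Fix this $r$, write $\sigma=\sigma_r$, and let $f=\sigma^{-1}\one_A$. Choose $B^0=\Bohr(\Gamma,\rho_0)\in\mathcal B_r$ and $x_0\in G$ with
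\begin{equation}\label{E:mean}
\E_{x\in x_0+B^0}f(x)=1.
\end{equation}

\begin{definition}
A function $g\colon G\to\{0,\sigma^{-1}\}$ is \emph{spread} if $\E_{b\in B}\,g(x+b)\le1+\eps$ for all $x\in G$ and all $B\in\mathcal B_{r+1}$.
\end{definition}

The function $f$ is spread by the choice of $r$. By (B4), if $g$ is spread, then so is $y\mapsto g(x+\lambda y)$ for all $x\in G$ and $\lambda\ne0$.

Let $\Gamma'$ consist of $\Gamma$ and the character $x\mapsto e^{2\pi ix/M}$, and let $d=|\Gamma'|$. Using (B2), choose regular Bohr sets
$$
B^j=\Bohr(\Gamma',\rho_j),\qquad\kappa\rho_{j-1}/2\le\rho_j\le\kappa\rho_{j-1},\qquad j=1,\dots,5.
$$
Then $B^0\supset B^1\supset\dots\supset B^5$, all these sets belong to $\mathcal B_{r+1}$, and
\begin{equation}\label{E:sizes}
d\le2+r\ell^{27}\le3\ell^{31},\qquad\rho_5\ge e^{-r\ell^6-6\ell^4}\ge2\pi e^{-3\ell^{10}}.
\end{equation}
By (B3), for $0\le j\le4$ we have $|B^j+B^{j+1}|\le2|B^j|$, and
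\begin{equation}\label{E:inv}
|B^j\triangle(B^j+y)|\le\kappa^{1/2}|B^j|
\end{equation}
whenever $y$ is a sum of at most $\kappa^{-1/3}$ elements of $B^{j+1}$. Shifting an average of a function bounded by $e^{3\ell}$ by means of \eqref{E:inv} therefore costs $O(\kappa^{1/3})$, which is much less than $\eps$.

In the rest of this section, $u$ is uniform on $B^2$, and $v=v_3+v_4$, $v'=v_3'+v_4'$, where $v_j,v_j'$ are uniform on $B^j$. These five variables are independent.

\subsection{Progressions in spread sets}

\begin{lemma}\label{L:sift}
If $g$ is spread and $\lambda=\pm a_2$, then
$$
\norm{\E_u\,g(u+\lambda v)g(u+\lambda v')}_k\le1+10\eps,
$$
the norm being taken with respect to $(v,v')$.
\end{lemma}
\begin{proof}
Fix $v_4$ and $v_3'$, and let $g_1(y)=g(y+\lambda v_4)$ and $g_2(y)=g(y+\lambda v_3')$. For $b\in B^3$, $b'\in B^4$, and $y\in G$, put
$$
\phi(b,b')=\E_u\,g_1(u+\lambda b)g_2(u+\lambda b'),\qquad\psi(y)=\E_u\,g_1(u+\lambda y)g_2(u).
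$$
It suffices to prove that $\E_{b,b'}\phi^k\le(1+10\eps)^k$. Suppose that this fails.

By \eqref{E:inv}, $|\phi(b,b')-\psi(b-b')|\le\eps$. Let
$$
S=\{y\in B^3+B^4:\psi(y)\ge1+7\eps\},
$$
so that $|S|\le2|B^3|$. If $b-b'\notin S$ then $\phi(b,b')\le1+8\eps$. As $k\eps=\ell$, it follows that
\begin{equation}\label{E:outside}
\E_{b,b'}\,\phi^k\one_{b-b'\notin S}\le(1+8\eps)^k\le\frac\eps2\,\E_{b,b'}\phi^k.
\end{equation}

Choose $u_1,\dots,u_k$ independently and uniformly from $B^2$, and let
\begin{align*}
X&=\{b\in B^3:g_1(u_i+\lambda b)\ne0\text{ for all }i\},\\
Y&=\{b'\in B^4:g_2(u_i+\lambda b')\ne0\text{ for all }i\}.
\end{align*}
A given pair $(b,b')$ lies in $X\times Y$ with probability $\sigma^{2k}\phi(b,b')^k$. Let $\xi$ be the density of $X\times Y$ in $B^3\times B^4$, and let $\xi'$ be the density of the subset on which $b-b'\notin S$. Then $\E\xi\ge\sigma^{2k}\ge e^{-2\ell^5}$, and $\E\xi'\le(\eps/2)\E\xi$ by \eqref{E:outside}. Hence $\xi-\xi'/\eps\ge\frac12e^{-2\ell^5}$ for some choice of the $u_i$. For this choice, $X$ and $Y$ have density at least $\frac12e^{-2\ell^5}$ in $B^3$ and $B^4$ respectively, and
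\begin{equation}\label{E:popular}
\Pr\nolimits_{b\in X,\,b'\in Y}(b-b'\in S)\ge1-\eps.
\end{equation}
If $|X|>|S|$, keep only the $|S|$ elements $b\in X$ for which $\Pr_{b'\in Y}(b-b'\in S)$ is largest. This preserves \eqref{E:popular}. In either case,
$$
\tfrac14e^{-2\ell^5}\le|X|/|S|\le1,\qquad|Y+B^5|\le2|B^4|\le4e^{2\ell^5}|Y|.
$$

Apply Theorem~\ref{T:SS} with $B=B^5$. Here $d'\ll\ell^{26}$, so the resulting Bohr set $B'$ has rank at most $d+O(\ell^{26})$ and radius between $\rho_5e^{-2\ell^5}$ and $\rho_5$. By \eqref{E:sizes}, $B'\in\mathcal B_{r+1}$. Since $\psi\ge0$, \eqref{E:popular} gives
$$
\E_{b\in X,\,b'\in Y,\,y\in B'}\,\psi(b-b'+y)\ge(1+7\eps)(1-2\eps)>(1+\eps)^2.
$$
But $g$ is spread, so for every $y_0\in G$,
$$
\E_{y\in B'}\,\psi(y_0+y)=\E_u\bigl(g_2(u)\,\E_{y\in B'}\,g_1(u+\lambda y_0+\lambda y)\bigr)\le(1+\eps)^2.
$$
This is a contradiction.
\end{proof}

\begin{lemma}\label{L:count}
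Let $g_0,g_1,g_2$ be spread, and put
$$
E_0=\E\,g_0(u),\qquad E_1=\E\,g_1(v+v'),\qquad E_2=\E\,g_2(u).
$$
Then
$$
\bigl|\E\,g_0(u-a_2v)\,g_1(v+v')\,g_2(u+a_2v')-1\bigr|\ll\sum_{j=0}^2(1+2\eps-E_j).
$$
\end{lemma}
\begin{proof}
Write $\delta_j=1+2\eps-E_j$. We have $0\le E_j\le1+\eps$ (for $j=1$, average over $v_3$ first). Thus $\eps\le\delta_j\le2$ and $|1-E_j|\le\delta_j$. Let
$$
F_0(u,v)=g_0(u-a_2v)-1,\qquad F_2(u,v)=g_2(u+a_2v)-1,
$$
and for $j=0,2$ let $P_j(v,v')=\E_uF_j(u,v)F_j(u,v')$. All moments of $P_j$ are nonnegative, because
\begin{equation}\label{E:moments}
\E P_j^i=\E_{u_1,\dots,u_i}\bigl(\E_vF_j(u_1,v)\cdots F_j(u_i,v)\bigr)^2.
\end{equation}

By \eqref{E:inv}, $\E_uF_j(u,v)=E_j-1+O(\kappa^{1/3})$ for every $v$. Therefore
$$
1+P_0(v,v')=\E_u\,g_0(u-a_2v)g_0(u-a_2v')+2(1-E_0)+O(\kappa^{1/3}),
$$
and Lemma~\ref{L:sift} gives $\norm{1+P_0}_k\le1+13\delta_0$. Let $J=\lceil1/\delta_0\rceil$, so that $J\ell\le k$ and $J\delta_0\le3$. By the binomial theorem and \eqref{E:moments},
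$$
J^\ell\,\E P_0^\ell\le\binom{J\ell}{\ell}\E P_0^\ell\le\E(1+P_0)^{J\ell}\le(1+13\delta_0)^{J\ell}\le e^{39\ell}.
$$
As $\ell$ is even, $\norm{P_0}_\ell\ll\delta_0$. In the same way, $\norm{P_2}_\ell\ll\delta_2$.

Now let $R(v,v')=\E_uF_0(u,v)F_2(u,v')$. By the Cauchy--Schwarz inequality and \eqref{E:moments},
$$
\E R^\ell=\E_{u_1,\dots,u_\ell}\Bigl(\E_v\prod_{i=1}^\ell F_0(u_i,v)\Bigr)\Bigl(\E_{v'}\prod_{i=1}^\ell F_2(u_i,v')\Bigr)\le\bigl(\E P_0^\ell\cdot\E P_2^\ell\bigr)^{1/2},
$$
and so $\norm{R}_\ell\ll\delta_0+\delta_2$. Moreover, for all $v,v'$,
$$
\E_u\,g_0(u-a_2v)g_2(u+a_2v')=1+R(v,v')+O(\delta_0+\delta_2).
$$
Multiply by $g_1(v+v')$ and average. Since $0\le g_1\le e^\ell$, we have
$$
\norm{g_1(v+v')}_{\ell/(\ell-1)}\le eE_1^{1-1/\ell}\ll1.
$$
By H\"older's inequality, the average in the statement is $E_1+O(\delta_0+\delta_2)$, as required.
\end{proof}

\subsection{Equidistribution of the differences}
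Represent the elements of $B^1$ by integers in $(-M/2,M/2)$. Because $\Gamma'$ contains the character $e^{2\pi ix/M}$, these integers lie in $[-\kappa M,\kappa M]$. Consequently \eqref{E:inv} with $j=1$ also holds for sets of integers. By (B1) and \eqref{E:sizes},
\begin{equation}\label{E:big}
|B^0|\ge|B^1|\ge e^{-9\ell^{41}}M>1,
\end{equation}
so the largest element $b_*$ of $B^1$ is positive. Choose, independently of each other and of $u,v,v'$, uniformly random elements
$$
x\in x_0+B^0\subset G,\qquad m\in2b_*+B^1\subset\Z,\qquad t\in[H],
$$
and put
$$
n=tm,\qquad\Phi(x,n)=\prod_{j=0}^2f(x+a_jn).
$$
Then $1\le n\le3\kappa HM\le N/a_2$ and $0\le\Phi\le e^{3\ell}$. The factor $t$ is there to make $n+s$ easy to sieve. For fixed $m$, the congruence $tm+s\equiv0\pmod q$ has at most one solution $t$ modulo $q$, and hence
\begin{equation}\label{E:div}
\Pr(q\mid n+s)\le\frac1q+\frac1H\qquad\text{for every }q\ge1.
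\end{equation}

\begin{lemma}\label{L:equi}
For every integer $1\le q\le H$,
$$
\bigl|\E\,\one_{q\mid n+s}\bigl(\Phi(x,n)-1\bigr)\bigr|\ll\eps\Pr(q\mid n+s)+\kappa^{1/3}.
$$
\end{lemma}
\begin{proof}
It suffices to prove this for each fixed $t$. Define the integers
$$
u_0=(a_2-a_1)v',\qquad u_1=u,\qquad u_2=-a_1v.
$$
Replace $m$ by $m+q(u_0+u_1+u_2)$ and $x$ by $x-tq(a_1u_1+a_2u_2)$. The first shift is a sum of $O(H)$ elements of $B^2$, and the second is a sum of $O(H^2)$ elements of $B^1$. By \eqref{E:inv} the cost is $O(\kappa^{1/3})$. The condition $q\mid n+s$ is unaffected.

This is the substitution \eqref{E:subst} with $tqu_i$ in place of $u_i$. It turns $\Phi(x,n)$ into
$$
g_0(u-a_2v)\,g_1(v+v')\,g_2(u+a_2v'),\qquad g_j(y)=f(x+a_jn+tq\lambda_jy),
$$
where $\lambda_0=-a_1$, $\lambda_1=a_1(a_2-a_1)$, and $\lambda_2=a_2-a_1$. Since $0<|tq\lambda_j|<M$, the functions $g_j$ are spread. Let $E_j=E_j(x,m)$ be their means as in Lemma~\ref{L:count}. That lemma bounds the quantity to be estimated by
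$$
\ll\E_m\Bigl(\one_{q\mid tm+s}\sum_{j=0}^2\bigl(1+2\eps-\E_xE_j(x,m)\bigr)\Bigr)+\kappa^{1/3}.
$$
For fixed $m$, $E_j(x,m)$ is an average of values $f(x+y)$, where $y$ does not depend on $x$ and is a sum of $O(H^2)$ elements of $B^1$. By \eqref{E:mean} and \eqref{E:inv}, $\E_xE_j(x,m)=1+O(\kappa^{1/3})$. The lemma follows.
\end{proof}

\section{The Cram\'er model}\label{sec:model}

\begin{proof}[Proof of Theorem~\ref{T:model}]
We keep the random variables $x,m,t,n$ of Lemma~\ref{L:equi}, and set
$$
w=e^{40\ell},\qquad z=e^{\ell^{43}}.
$$
Then $w\le z\le Q$. We sieve by the primes in three ranges.

\medskip
\emph{Primes below $w$.} Let $V=\prod_{p<w}p/(p-1)\ll\ell$. For fixed $m$, the set of $t\bmod p$ with $p\mid tm+s$ has density $1/p$ or $0$. Since $H\ge w^{3\log w}$, Lemma~\ref{L:brun} gives
\begin{equation}\label{E:mass}
\E\,\Lambda_w(n+s)\ge1-O(Vw^{-2}).
\end{equation}
Next apply \eqref{E:bonf}, with $J=\ell$, to the number of primes $p<w$ dividing $n+s$. Letting $q$ run over squarefree integers with all prime factors less than $w$, and writing $\nu(q)$ for the number of prime factors, we get
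\begin{multline*}
\bigl|\E\,\Lambda_w(n+s)(\Phi(x,n)-1)\bigr|\\
\le V\sum_{\nu(q)<\ell}\bigl|\E\,\one_{q\mid n+s}(\Phi(x,n)-1)\bigr|+Ve^{3\ell}\sum_{\nu(q)=\ell}\Pr(q\mid n+s).
\end{multline*}
All these $q$ are at most $w^\ell\le H$, so $\Pr(q\mid n+s)\le2/q$ by \eqref{E:div}. By Lemma~\ref{L:equi}, the right side is
$$
\ll V\eps\prod_{p<w}\Bigl(1+\frac1p\Bigr)+VH\kappa^{1/3}+Ve^{3\ell}\frac{(2\log\ell)^\ell}{\ell!}\ll\ell^2\eps=\frac1\ell.
$$
Together with \eqref{E:mass}, this shows that
\begin{equation}\label{E:small}
\E\,\Lambda_w(n+s)\Phi(x,n)\ge1-O(1/\ell).
\end{equation}

\medskip
\emph{Primes between $w$ and $z$.} Let $L=\lceil z^{3\log z}\rceil$. By the pigeonhole principle and \eqref{E:sizes}, there is an integer $h_0$ with
$$
1\le h_0\le\lceil6\pi a_2L/\rho_2\rceil^d\le e^{\ell^{118}}
$$
and $|\gamma(h_0)-1|\le\rho_2/(3a_2L)$ for all $\gamma\in\Gamma'$. For $|j|\le3a_2L$, the integer $jh_0$ lies in $(-M/2,M/2)$ and belongs to $B^2$.

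Fix $t$ and let $h=th_0$. Adding $(hj,hj')$ to $(x,n)$ amounts to adding $tjh_0$ to $x$ and $j'h_0$ to $m$. By \eqref{E:inv}, Lemma~\ref{L:compare} applies, conditionally on $t$, with $\tau=2\kappa^{1/2}$. The integer $h$ has $O(\ell^{118})$ prime factors. A prime dividing $t$ never divides $n+s=tm+s$, so only the primes dividing $h_0$ contribute a term $\Pr(p\mid n+s)$. These primes do not depend on $t$. We can therefore average over $t$ and use \eqref{E:div}, which bounds each such term by $2/w$. Recalling that $\sigma^{-3}\le e^{3\ell}$, we obtain
$$
\bigl|\E\,(\Lambda_z-\Lambda_w)(n+s)\Phi(x,n)\bigr|\ll e^{3\ell}\Bigl(\ell e^{-5\ell}+\ell^{43}\Bigl(\kappa^{1/2}+\frac{\ell^{118}}w\Bigr)\Bigr)\ll e^{-\ell}.
$$
With \eqref{E:small}, this gives $\E\,\Lambda_z(n+s)\Phi(x,n)\ge1/2$.

The pair $(x,n)$ takes each value with probability at most $1/(|B^0||B^1|)$, since this holds for each fixed $t$. We now return to ordinary sums. By \eqref{E:big},
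\begin{equation}\label{E:global}
\sum_{x\in G}\ \sum_{1\le n\le N/a_2}\Lambda_z(n+s)\prod_{j=0}^2\one_A(x+a_jn)\ge\frac{\sigma^3}2|B^0||B^1|\ge e^{-19\ell^{41}}M^2.
\end{equation}

\medskip
\emph{Primes between $z$ and $Q$.} Apply Lemma~\ref{L:compare} with $(z,Q)$ in place of $(w,z)$, with $h=1$, and with the uniform distribution on the range of summation in \eqref{E:global}. We can take $\tau\ll Q^{3\log Q}/N$, and then $\tau\log Q\ll N^{-1/2}\le1/z$. Thus replacing $\Lambda_z$ by $\Lambda_Q$ changes the sum in \eqref{E:global} by $O(M^2z^{-1/8}\log z)$, which is less than half of its lower bound. The resulting sum is therefore at least $e^{-\ell^{42}}N^2$.

Finally, if $x\in[N]$ and $1\le n\le N/a_2$, then $x+a_jn\le2N<M$. Hence every pattern counted in $G$ is a pattern in $\Z$.
\end{proof}

\section{Recurrence}\label{sec:recur}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $c=\min(1/500,c_1/50)$. Let $\ell$ be the least even integer that is large enough for Theorem~\ref{T:model} and for the estimates below, and that satisfies $4e^{-\ell}\le\alpha$. Then $\ell\ll\log(2/\alpha)\ll(\log N)^c$, so for large $N$ we have
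\begin{equation}\label{E:range}
\ell^{430}\le\log N,\qquad\ell^{44}\le(\log N)^{c_1}.
\end{equation}
For a real function $\theta$ on $[N]$, put
$$
\mathcal T(\theta)=\sum_{y\in[N]}\sum_{x\in\Z}\theta(y)\prod_{j=0}^2\one_A\bigl(x+a_j(y-s)\bigr).
$$
This sum is unchanged if we work modulo $10a_2N$ and extend $\theta$ by zero. Making the substitution \eqref{E:subst}, with the $u_i$ uniform in that group, and applying Lemma~\ref{L:cs}, we get
\begin{equation}\label{E:gvn}
|\mathcal T(\theta)|\ll N^2\norm{\theta}_{U^3[N]}.
\end{equation}

Every nonzero term in Theorem~\ref{T:model} has $n+s\in[N]$, because $a_2n<N$ and $\Lambda_Q(0)=0$. Hence $\mathcal T(\Lambda_Q)\ge e^{-\ell^{42}}N^2$. We claim that
\begin{equation}\label{E:siegel}
\mathcal T(\tilde\Lambda)\ge e^{-2\ell^{43}}N^2.
\end{equation}
This is clear if there is no exceptional zero. If there is one and $q_0>e^{\ell^{43}}$, then \eqref{E:gvn} and Theorem~\ref{T:primes} give
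$$
\mathcal T(\tilde\Lambda)\ge\bigl(e^{-\ell^{42}}-O(e^{-c_1\ell^{43}})\bigr)N^2,
$$
which suffices. If $q_0\le e^{\ell^{43}}$, we use the classical bound $1-\beta\gg q_0^{-1/2}(\log q_0)^{-2}$; see \cite[Chapter~11]{MV}. It shows that for all $y\ge2$,
$$
\tilde\Lambda(y)\ge(1-2^{\beta-1})\Lambda_Q(y)\gg e^{-\ell^{43}}\Lambda_Q(y).
$$
The value $y=1$ contributes $O(N\log N)$ to $\mathcal T(\Lambda_Q)$, and $\tilde\Lambda(1)\ge0$. So \eqref{E:siegel} holds in this case too.

By Theorem~\ref{T:primes}, \eqref{E:range}, and \eqref{E:gvn}, we have $|\mathcal T(\Lambda-\tilde\Lambda)|\ll e^{-\ell^{44}}N^2$. Proper prime powers contribute $O(N^{3/2})$ to $\mathcal T(\Lambda)$. Thus the primes contribute at least $\frac12e^{-2\ell^{43}}N^2$. Each pair $(x,p)$ is counted with weight at most $\log N$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:recurrence}]
For $y\in X$, let $A_y=\{x\in[N]:T^xy\in A\}$. Since $\int|A_y|\,d\mu=\alpha N$, we have $|A_y|\ge\alpha N/2$ on a set of $y$ of measure at least $\alpha/2$. If the constant in the hypothesis is large enough, Theorem~\ref{T:main} applies to each such $A_y$, with $\alpha/2$ in place of $\alpha$. The pairs $(x,p)$ that it counts satisfy $x,p\le N$. Integrating over $y$ and using the invariance of $\mu$, we get
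$$
N\sum_{p\le N}\mu\bigl(A\cap T^{-a_1(p-s)}A\cap T^{-a_2(p-s)}A\bigr)\ge\frac\alpha2\exp\bigl(-O(\log^{43}(4/\alpha))\bigr)\frac{N^2}{\log N}.
$$
As $\pi(N)\ll N/\log N$, this completes the proof.
\end{proof}

The following familiar construction shows that the lower bound must be super-polynomially small. Take $(a_1,a_2)=(1,2)$, and let $E\subset[L]$ be a Behrend set~\cite{Be}, of density $\exp(-O(\sqrt{\log L}))$ and with no three-term progression. Let $T$ be the rotation of $\mathbb R/\Z$ by an irrational $\vartheta$, and let
$$
A=\bigcup_{j\in E}\Bigl[\frac j{4L},\ \frac j{4L}+\frac1{16L}\Bigr).
$$
Three points of $A$ in arithmetic progression lie in the same interval. So $A\cap T^{-n}A\cap T^{-2n}A$ is empty unless $n\vartheta$ is within $1/16L$ of an integer. By Vinogradov's theorem, $(p-s)\vartheta$ is equidistributed modulo $1$. The upper limit of the averages in Theorem~\ref{T:recurrence} is therefore at most $1/8L$, while $\log L\gg\log^2(1/\mu(A))$.

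\section{Further generalizations}\label{sec:further}

One expects that, for every $k$, a subset of $[N]$ with no $k$-term progression of difference $p-1$ has density at most $\exp(-(\log N)^{c_k})$ when $N$ is large. For arbitrary differences, a bound of this shape is the main result of a recent preprint of OpenAI~\cite{O}. We have not been able to prove the shifted prime version for any $k\ge4$.

Theorem~\ref{T:primes} is known for all Gowers norms, and the arguments of Section~\ref{sec:lemmas} do not depend on the length of the pattern. What is missing is an analog of Lemma~\ref{L:equi}, that is, an asymptotic count of progressions in each residue class of the difference. Lower bounds for the count along subgroups, which is what Szemer\'edi's theorem supplies directly, do not appear to be enough. Indeed, for large $w$ the nonnegative function
$$
n\longmapsto\sum_{w\le p<2w}\one_{p\mid n+1}
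$$
has mean $\gg1/\log w$ on $D\Z$ for every $D\le e^{w/2}$, yet it vanishes whenever $n+1$ is a prime exceeding $2w$. The increment theorem of \cite{O} is stated for sets with no progressions at all, so it does not apply as it stands.

The same question arises for two commuting transformations, where the pattern is a corner $(x,y)$, $(x+p-1,y)$, $(x,y+p-1)$. For arbitrary side lengths, a quasi-polynomial bound was proved by Jaber, Liu, Lovett, Ostuni, and Sawhney~\cite{JLLOS}. Here too we leave the shifted prime version open.

\end{document}
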